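\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Nilpotent orbit closures, orbital varieties and Bruhat cells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rque}[Thm]{Remark}
\newtheorem{Exam}[Thm]{Example}
\def\pit{{\mathbb P}}
\def\rit{{\mathbb R}}
\def\0{{\mathcal O}}
\def\B{{\mathcal B}}
\def\g{{\mathfrak g}}
\def\b{{\mathfrak b}}
\def\n{{\mathfrak n}}
\def\Ad{\mathop{\rm Ad}\nolimits}
\begin{document}
\maketitle
\begin{abstract}
We prove, uniformly in all types, that the intersection of a nilpotent orbit
closure $\overline{\0}$ with the nil-radical of a Borel sub-algebra is
equidimensional, its components being the closures of the orbital varieties of $\0$.
More generally, for a conjugation-stable subset of a reductive group, taking the closure
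commutes with intersecting with any union of Bruhat cells.
\end{abstract}

\section{Introduction}

Let $\g$ be a complex semi-simple Lie algebra, $\b$ a Borel sub-algebra and $\n$
its nil-radical. For a nilpotent orbit $\0 \subset \g$, the irreducible components
of $\0 \cap \n$ are called the {\em orbital varieties} of $\0$. By results of
Steinberg and Spaltenstein (\cite{St}, \cite{Sp1}), they all have dimension
$\frac12 \dim \0$. The associated variety of a simple highest weight module is a union
of closures of orbital varieties (\cite{Jo}), and the description of
these closures is a long-standing open problem (see \cite{Me3}, \cite{DR}).

The first question in this problem concerns the union of the closures. Do we have
$$ \overline{\0 \cap \n} = \overline{\0} \cap \n \ ? \eqno(*) $$
Equivalently, is $\overline{\0} \cap \n$ equidimensional? The right-hand side contains
the orbital varieties of all smaller orbits, and one has to show that none of them
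gives an extra component. In $\mathfrak{sl}_n$, Melnikov has studied the closures in
detail by means of Young tableaux (\cite{Me1}, \cite{Me2}). To the best of
our knowledge $(*)$ is due to her in that case, for which we claim no novelty, and
it was not known for general $\g$. Outside type $A$ the closure of a single
orbital variety can behave badly: it may meet a smaller orbit in a sub-variety which is
not Lagrangian (\cite{Me3}).

We prove (Corollary \ref{orbital}) that $(*)$ holds for every nilpotent orbit of
every $\g$. Thus if $\0' \subset \overline{\0}$, each orbital variety of $\0'$ lies in
the closure of an orbital variety of $\0$. In fact we prove (Theorem \ref{pure} and Theorem \ref{open})
that for any irreducible closed $Z \subset \g$ stable under the adjoint action, the
intersection $Z \cap \b$ is equidimensional and each of its components sweeps out
$Z$. Consequently $\overline{A \cap \b} = \overline{A} \cap \b$ for every
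stable subset $A$. The same holds in a reductive group, in any characteristic.

The proof uses no classification. Spaltenstein (\cite{Sp1}) showed that a Springer
fiber is equidimensional by moving a component of maximal dimension along the
lines of the flag variety. We run his argument over a base (Proposition \ref{key}) and
combine it with a strict dimension inequality for stable sub-varieties (Lemma \ref{delta}).
The result can be read in three other ways:

(i) If $x \in \overline{\0}$, then $x$ can be approximated by elements of $\0$ inside
{\em any} Borel sub-algebra containing $x$.

(ii) The conjugates of an open subset of a Borel or parabolic sub-algebra
form an open subset of $\g$ (Theorem \ref{open}), although the
Grothendieck-Springer map is not open.

(iii) In good characteristic, the cohomology ring of the first Frobenius kernel of
a Borel subgroup is equidimensional (Corollary \ref{frob}).
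\vspace{0.2 cm}

In the last section we pass from a Borel subgroup $B$ to the Bruhat cells $BwB$.
Their intersections with conjugacy classes have been studied in \cite{EG},
\cite{CLT} and \cite{Lu2}, and for certain braids in \cite{KW}, mainly in order to decide
when they are empty. We prove (Theorem \ref{bruhat}) that $A \cap BwB$ is dense in
$\overline{A} \cap BwB$, for every stable subset $A$ and every $w$.
When $w$ is elliptic of minimal length, this is a consequence of transversality.
The case $w=1$, where transversality fails, is the result above. We show
that the general case reduces to these two. In particular, among the classes $C$ meeting $BwB$, the
dimension of $C \cap BwB$ increases strictly with the closure order
(Corollary \ref{classes}).
\vspace{0.2 cm}

{\em Notations:} From now on $G$ is a connected reductive group over an algebraically
closed field $k$. We fix a Borel subgroup $B$ and write $\b$ for its Lie algebra
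and $\n$ for that of its unipotent radical. The variety of Borel subgroups is $\B = G/B$,
of dimension $N$. The Weyl group is $W$, with simple reflections $S$ and length
function $\ell$. For $I \subset S$, we have the standard parabolic subgroup $P_I$,
its Levi subgroup $L_I$ and the group $W_I$, with longest element $w_I$.
The letter $V$ stands for either $G$, in any characteristic, or $\g = Lie(G)$, in
characteristic zero. For a closed subgroup $H$, we put $V_H = H$ in the first case
and $V_H = Lie(H)$ in the second. The group $G$ acts on $V$ and on $\B$ by
conjugation, denoted by a dot, and {\em stable} means stable under this action.
All varieties are reduced and carry the Zariski topology.

\section{Components of maximal dimension}

The Grothendieck-Springer map is the first projection
$$ \pi: \tilde{V} = \{ (x, B') \in V \times \B \mid x \in V_{B'} \}
\simeq G \times^B V_B \to V. $$
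It is projective and surjective. We denote its fiber over $x$ by $\B_x$.

A {\em gallery} of type $(s_1, \cdots, s_n)$ is a sequence $B_0, \cdots, B_n$ of Borel
subgroups such that $(B_{i-1}, B_i)$ is in relative position $s_i \in S$.
It is {\em minimal} if the word $s_1 \cdots s_n$ is reduced. If $(B', B'')$ is in relative position
$w$, then for each reduced word of $w$ there is a unique gallery of this type
from $B'$ to $B''$, and it depends algebraically on the pair $(B', B'')$.
The following fact is standard.

\begin{Lem} \label{gallery}
Let $B_0, \cdots, B_n$ be a minimal gallery, with Lie algebras $\b_0, \cdots, \b_n$. For all $i$ we have
$$B_0 \cap B_n \subset B_i \quad \text{and} \quad \b_0 \cap \b_n \subset \b_i \subset \b_0 + \b_n.$$
\end{Lem}
\begin{proof}
Choose a maximal torus $T \subset B_0 \cap B_n$ and identify $W$ with $N_G(T)/T$ by
means of $B_0$. By uniqueness of the gallery, $B_i = (s_1 \cdots s_i) \cdot B_0$.
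As the word is reduced, each root changes its sign at most once along the gallery. So
a root which is positive for both $B_0$ and $B_n$ is positive for $B_i$, and a root which is
positive for $B_i$ is positive for $B_0$ or for $B_n$. This gives the
inclusions of Lie algebras. It also gives the first inclusion, since $B_0 \cap B_n$ is
generated by $T$ and the root subgroups that it contains.
\end{proof}

When $Z$ is a unipotent point, the next proposition is the theorem of \cite{Sp1},
whose method we follow.

\begin{Prop} \label{key}
Let $Z$ be a non-empty closed subset of $V$ and $\Sigma$ the union of the
irreducible components of $\pi^{-1}(Z)$ of maximal dimension. Then
$\Sigma = \pi^{-1}(\pi(\Sigma))$.
\end{Prop}
\begin{proof}
Put $D = \dim \pi^{-1}(Z)$. Fix $s \in S$ and let $q: \B \to G/P_{\{s\}}$ be the
natural $\pit^1$-bundle, where $G/P_{\{s\}}$ is regarded as a variety of parabolic
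subgroups. Consider
\begin{align*}
\tilde{V}_s &= \{ (x, P) \in V \times G/P_{\{s\}} \mid x \in V_P \}, \\
\hat{V}_s &= \{ (x, B') \in V \times \B \mid x \in V_{q(B')} \}.
\end{align*}
The map $p = id \times q: \hat{V}_s \to \tilde{V}_s$ is a $\pit^1$-bundle.
The variety $\hat{V}_s \simeq G \times^B V_{P_{\{s\}}}$ is smooth and contains
$\tilde{V}$ as a closed irreducible sub-variety of codimension 1. Hence $\tilde{V}$
is locally defined in $\hat{V}_s$ by one equation.

Let $X$ be an irreducible component of $\Sigma$ and $\hat{X} = p^{-1}(p(X))$. This is an
irreducible closed subset of $\hat{V}_s$ which contains $X$ and lies over $Z$. We claim that
$$ \hat{X} \cap \tilde{V} \subset \Sigma. $$
This is clear if $\hat{X} = X$. Otherwise $\dim \hat{X} \geq D+1$, so by Krull's principal ideal theorem
every irreducible component of $\hat{X} \cap \tilde{V}$ has dimension at least $D$. Such
a component is contained in $\pi^{-1}(Z)$, so it is a component of $\pi^{-1}(Z)$ of
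maximal dimension. This proves the claim.

The claim means that if $(x, B') \in \Sigma$, and $B'' \in \B_x$ is in relative position $s$
with $B'$, then $(x, B'') \in \Sigma$. This holds for every $s \in S$.
Now take $(x, B') \in \Sigma$ and an arbitrary $B'' \in \B_x$. By Lemma \ref{gallery}, a
minimal gallery from $B'$ to $B''$ is contained in $\B_x$. Applying the claim at
each step, we get $(x, B'') \in \Sigma$.
\end{proof}

\begin{Rque} \upshape
In general $\pi(\Sigma) \neq Z$, even for irreducible $Z$. If $Z$ is the line spanned by a
regular nilpotent element of $\mathfrak{sl}_3$, then $\pi^{-1}(Z)$ is the union of a
line and of the three-dimensional fiber over $0$, so $\pi(\Sigma) = \{0\}$. We will see that this does not happen
when $Z$ is stable.
\end{Rque}

\section{Stable subsets}

Let $\chi: V \to V/\!\!/G$ be the adjoint quotient. We need two classical facts.
First, each fiber of $\chi$ is a finite union of orbits. Second, for every $x \in V$,
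\begin{equation} \label{dim}
\dim \B_x = N - \tfrac12 \dim (G \cdot x).
\end{equation}
For unipotent elements, in any characteristic, these are proved in \cite{Lu1} and in
\cite{Sp2} (Chapter II, \S 10; see also \cite{St}). The nilpotent case in characteristic zero follows
by the exponential map. The general case follows from the Jordan decomposition, because $\B_x$ is a
finite disjoint union of Springer fibers of the connected centralizer of the semi-simple part of $x$.

For an irreducible closed stable subset $Z \subset V$, let $c(Z)$ be the maximal
dimension of an orbit in $Z$. The orbits of this dimension form a dense open
subset $Z^\circ \subset Z$. We put
$$ \delta(Z) = \dim Z - \tfrac12 c(Z). $$

\begin{Lem} \label{delta}
We have $\delta(Z) = \frac12 (\dim Z + \dim \overline{\chi(Z)})$. In particular, if
$Z' \subsetneq Z$ is also irreducible, closed and stable, then $\delta(Z') < \delta(Z)$.
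\end{Lem}
\begin{proof}
A fiber of $\chi|_Z$ is a finite union of orbits, so it has dimension at most $c(Z)$,
with equality if it meets $Z^\circ$. A general fiber meets $Z^\circ$, which gives
$\dim Z = c(Z) + \dim \overline{\chi(Z)}$ and hence the formula. The inequality follows from
$\dim Z' < \dim Z$ and $\chi(Z') \subset \chi(Z)$.
\end{proof}

\begin{Thm} \label{pure}
Let $Z \subset V$ be irreducible, closed and stable. Then

(i) $\pi^{-1}(Z)$ has pure dimension $N + \delta(Z)$ and each of its irreducible
components maps onto $Z$;

(ii) $Z \cap V_B$ has pure dimension $\delta(Z)$ and $G \cdot F = Z$ for each of
its irreducible components $F$.
\end{Thm}
\begin{proof}
By (\ref{dim}), all fibers of $\pi$ over $Z^\circ$ have dimension $N - \frac12 c(Z)$, so
$$\dim \pi^{-1}(Z^\circ) = N + \delta(Z).$$
Let $X$ be any irreducible component of $\pi^{-1}(Z)$. It is $G$-stable since $G$ is
connected, so $Z' = \pi(X)$ is irreducible, closed and stable. By (\ref{dim}) again, a general fiber of
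$X \to Z'$ has dimension at most $N - \frac12 c(Z')$, which gives
$$\dim X \leq N + \delta(Z').$$
By Lemma \ref{delta}, it follows that $\dim \pi^{-1}(Z) = N + \delta(Z)$ and that
every component of this dimension maps onto $Z$. Thus $\pi(\Sigma) = Z$ in the notation
of Proposition \ref{key}, and the proposition gives $\Sigma = \pi^{-1}(Z)$. This proves (i).

The variety $\pi^{-1}(Z) = G \times^B (Z \cap V_B)$ is a locally trivial fibration over $\B$.
As $B$ is connected, its irreducible components are the $G \times^B F$, where $F$ runs
over the irreducible components of $Z \cap V_B$. So (ii) follows from (i).
\end{proof}

We say that a morphism $f: Y \to V$ is {\em $G$-open} if $G \cdot f(\Omega)$ is open in $V$ for
every open subset $\Omega \subset Y$. No action of $G$ on $Y$ is required.

\begin{Lem} \label{formal}
(i) A morphism $f: Y \to V$ is $G$-open if and only if
$f^{-1}(\overline{A}) = \overline{f^{-1}(A)}$ for every stable subset $A \subset V$.

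(ii) If $f$ is $G$-open and $h: Y' \to Y$ is open, then $f \circ h$ is $G$-open.

(iii) If $Y$ is a union of locally closed sub-varieties on each of which $f$ is $G$-open,
then $f$ is $G$-open.

(iv) Let $X \subset V$ be a locally closed $B$-stable sub-variety. The inclusion $X \to V$ is $G$-open if and
only if the natural map $G \times^B X \to V$ is $G$-open.
\end{Lem}
\begin{proof}
(i) Suppose that $f$ is $G$-open and let $\Omega$ be the complement of
$\overline{f^{-1}(A)}$. The open set $G \cdot f(\Omega)$ does not meet $A$, so it does not meet
$\overline{A}$. This gives $f^{-1}(\overline{A}) \subset \overline{f^{-1}(A)}$, and the other inclusion
holds by continuity. Conversely, let $\Omega \subset Y$ be open and let $A$ be the complement of
$G \cdot f(\Omega)$. Then $\Omega$ does not meet $\overline{f^{-1}(A)} = f^{-1}(\overline{A})$.
As $\overline{A}$ is stable, it does not meet $G \cdot f(\Omega)$, so $A$ is closed.

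Claims (ii) and (iii) follow from the definition.

(iv) If $\Omega \subset X$ is open, then $G \times^B (B \cdot \Omega)$ is open in $G \times^B X$ and its image is
$G \cdot \Omega$. Conversely, if $\Omega' \subset G \times^B X$ is open, then $G \cdot \Omega' = G \times^B \Omega$
for an open subset $\Omega \subset X$, and its image is again $G \cdot \Omega$.
\end{proof}

\begin{Thm} \label{open}
Let $P$ be a parabolic subgroup of $G$. For every stable subset $A \subset V$, we have
$$ \overline{A \cap V_P} = \overline{A} \cap V_P. $$
Equivalently, $G \cdot \Omega$ is open in $V$ for every open subset $\Omega \subset V_P$.
\end{Thm}
\begin{proof}
We first show that $\pi$ is $G$-open. Let $Z$ be an irreducible component of
$\overline{A}$. It is stable and $A \cap Z$ is dense in $Z$. By Theorem \ref{pure},
an irreducible component $X$ of $\pi^{-1}(Z)$ maps onto $Z$. So the image of any
non-empty open subset of $X$ contains a non-empty open subset of $Z$, and hence meets $A$.
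Thus $X \subset \overline{\pi^{-1}(A)}$, which gives
$\pi^{-1}(\overline{A}) = \overline{\pi^{-1}(A)}$. By Lemma \ref{formal} (i) and (iv), the
theorem holds for $P = B$.

In general we may assume $B \subset P$. Every element of $V_P$ is $P$-conjugate to an element of
$V_B$, so $G \cdot \Omega = G \cdot ((P \cdot \Omega) \cap V_B)$. This set is open by the
first case. The equality of closures follows from Lemma \ref{formal} (i).
\end{proof}

\section{Orbital varieties}

\begin{Cor} \label{orbital}
Assume that $k$ has characteristic zero, or that $G$ is simple and simply connected and the
characteristic is good for $G$. Let $\0$ be a nilpotent orbit in $\g$. Then

(i) $\overline{\0} \cap \n = \overline{\0 \cap \n}$. This variety has pure dimension
$\frac12 \dim \0$, and its irreducible components are the closures of the orbital varieties of $\0$.

(ii) For any orbit $\0' \subset \overline{\0}$, every orbital variety of $\0'$ is
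contained in the closure of an orbital variety of $\0$.
\end{Cor}
\begin{proof}
In characteristic zero, we apply Theorem \ref{open} to $A = \0$ and Theorem \ref{pure} to
$Z = \overline{\0}$. Since $\overline{\0} \cap \b = \overline{\0} \cap \n$ and
$\delta(\overline{\0}) = \frac12 \dim \0$, we get (i).

In the second case, there is a $G$-equivariant isomorphism $\phi$ from the unipotent variety of $G$
to the nilpotent cone of $\g$ (the Springer isomorphism, see \cite{BR}). It sends $1$ to $0$, these being the unique closed orbits. Let $\lambda$ be a
regular cocharacter defining $B$. The unipotent radical $U$ of $B$ is the set of unipotent $u$ such that
$\lim_{t \to 0} \lambda(t) \cdot u = 1$, and $\n$ is the set of nilpotent $x$ such that
$\lim_{t \to 0} \lambda(t) \cdot x = 0$. So $\phi(U) = \n$, and (i) follows from the same two
theorems, applied to $V = G$ and the class $\phi^{-1}(\0)$.

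An orbital variety of $\0'$ is an irreducible subset of $\overline{\0} \cap \n$, so (ii)
follows from (i).
\end{proof}

\begin{Cor} \label{frob}
Let $G$ be simple and simply connected in good characteristic $p > 0$, and let $B_{(1)}$ be the
first Frobenius kernel of $B$. Then the spectrum of the even cohomology ring
$H^{ev}(B_{(1)}, k)$ is equidimensional.
\end{Cor}
\begin{proof}
By \cite{SFB}, the maximal spectrum of this ring is homeomorphic to
$\{ x \in \b \mid x^{[p]} = 0 \}$. By \cite{NPV}, in good characteristic the variety
$\{ x \in \g \mid x^{[p]} = 0 \}$ is the closure of a single nilpotent orbit $\0$.
So the maximal spectrum is homeomorphic to $\overline{\0} \cap \n$, and Corollary \ref{orbital} applies.
\end{proof}

The next two examples show the limits of Corollary \ref{orbital}. The first is an instance of the phenomenon
found in \cite{Me3}: the roles of $\0$ and $\0'$ in (ii) cannot be exchanged.

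\begin{Exam} \label{sp4} \upshape
Identify $\mathfrak{sp}_4(\mathbb{C})$ with the space of quadratic forms in Darboux coordinates
$p_1, p_2, q_1, q_2$, in such a way that $\n$ consists of the forms
$$ a p_1 q_2 + b p_2^2 + c p_1 p_2 + d p_1^2. $$
The closure of the sub-regular orbit meets $\n$ in the two hyperplanes $\{a = 0\}$ and
$\{b = 0\}$. The minimal orbit consists of the forms of rank one. It has a single orbital variety,
whose closure is $\{ a = 0, c^2 = 4bd \}$. This surface lies in the first hyperplane,
but it meets the second one only in a line.
\end{Exam}

\begin{Exam} \upshape
The analogue of $(*)$ for real orbits and the Euclidean topology is false, even for split groups. Keep the
notations of Example \ref{sp4} and let $\0^+$ be the $Sp_4(\rit)$-orbit of $p_1 q_2 + p_2^2$.
Its elements have rank 3 and signature $(2,1)$, so $b > 0$ on $\0^+ \cap \n$.
For $t \neq 0$, apply the symplectic substitution
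$$q_1 \mapsto q_1 - t^{-4} p_2, \quad q_2 \mapsto q_2 - t^{-4} p_1,$$
and then $(p_1, p_2, q_1, q_2) \mapsto (t^2 p_1, t p_2, t^{-2} q_1, t^{-1} q_2)$. We find that
$t p_1 q_2 + t^2 p_2^2 - p_1^2$ lies in $\0^+$. So the closure of $\0^+$ contains $-p_1^2$, and hence its
conjugate $-p_2^2$. The latter is a point of $\n$ with $b = -1$, so it is not in the closure of $\0^+ \cap \n$.
\end{Exam}

\section{Bruhat cells}

In this section $V = G$ and the characteristic is arbitrary.

\begin{Thm} \label{bruhat}
For every $w \in W$, the inclusion $BwB \to G$ is $G$-open. Hence if $X$ is any
union of Bruhat cells and $A \subset G$ is stable, then $A \cap X$ is dense in $\overline{A} \cap X$.
\end{Thm}

We first recall what we need about $W$. Write $w \to w'$ if $w' = sws$ for some
$s \in S$ and $\ell(w') \leq \ell(w)$. Let $\hat{w}$ be the canonical lift of $w$ to the positive
braid monoid.

\begin{Thm}[Geck-Pfeiffer, Geck-Michel] \label{GP}
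For every $w \in W$, there exist a chain $w \to \cdots \to v$ (possibly of length zero), a subset $I \subset S$ and an integer
$d \geq 1$, such that $v \in W_I$ and $\hat{v}^d$ is left divisible by $\hat{w}_I$ in the
positive braid monoid of $W_I$.
\end{Thm}

This combines results of \cite{GP} (\S\S 3.1, 3.2 and 4.3), as follows. There is a chain from
$w$ to an element $v'$ of minimal length in its conjugacy class. If $I$ is the support
of $v'$, then the class of $v'$ in $W_I$ is elliptic (cuspidal), so all its elements of minimal length are
joined by chains. One of them is a good element $v$ in the sense of \cite{GM}, and
a power of $\hat{v}$ is then left divisible by $\hat{w}_I^2$. Proofs free of case-by-case analysis
are given in \cite{HN}.

The next lemma is an infinitesimal form of an argument of Lusztig
(\cite{Lu2}, \S 5 and \cite{Lu3}, \S 3). We include the proof.

\begin{Lem} \label{smooth}
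Let $v \in W$ be such that some power $\hat{v}^d$ is left divisible by $\hat{w}_S$. Then the
map $h: G \times BvB \to G$, $(y, g) \mapsto y g y^{-1}$, is smooth.
\end{Lem}
\begin{proof}
The source and the target are smooth and $h$ is equivariant, so it suffices to show that the differential is surjective
at each point $(1, g)$. After right translation to $\g$, its image contains
$$ (1 - \Ad g) \g + \b + (\Ad g) \b. $$
Let $\xi \in \g^*$ vanish on this subspace, and let $\B^\xi$ be the set of Borel subgroups on
whose Lie algebra $\xi$ vanishes. Since $\xi$ is fixed by $g$ and vanishes on $\b$, the set $\B^\xi$ contains
$g^i \cdot B$ for all $i$. By Lemma \ref{gallery}, it contains every minimal gallery between two
of its elements.

The pairs $(g^i \cdot B, g^{i+1} \cdot B)$ are in relative position $v$, so $\B^\xi$
contains a gallery whose type is a word representing $\hat{v}^d$. A braid move on
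this word replaces a minimal sub-gallery by another minimal gallery with the same ends, and the latter
is again in $\B^\xi$. So every word representing $\hat{v}^d$ is the type of a gallery in $\B^\xi$.
By assumption, one such word begins with a reduced word of $w_S$. Thus $\B^\xi$ contains
two opposite Borel subgroups. Their Lie algebras span $\g$, so $\xi = 0$.
\end{proof}

\begin{Prop} \label{minimal}
Let $v$ and $I$ be as in Theorem \ref{GP}. Then the inclusion $BvB \to G$ is $G$-open.
\end{Prop}
\begin{proof}
Put $P = P_I$, $L = L_I$ and $B_L = B \cap L$. The cell $BvB$ is the pre-image of
$B_L v B_L$ under the projection $P \to L$. Hence the conjugation map
$$ h: L \times BvB \to P $$
is the base change of the conjugation map $L \times B_L v B_L \to L$ along this projection.
By Lemma \ref{smooth} applied to $L$, the map $h$ is smooth, hence open. For an open subset
$\Omega \subset BvB$, the set $L \cdot \Omega = h(L \times \Omega)$ is therefore open in $P$. By Theorem
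\ref{open}, the set $G \cdot \Omega = G \cdot (L \cdot \Omega)$ is open in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bruhat}]
We use the reduction method of Deligne and Lusztig (\cite{DL}, \S 1). Consider the variety
$$ Y_w = \{ (g, B') \in G \times \B \mid (B', g \cdot B') \text{ is in relative position } w \}, $$
which is isomorphic to $G \times^B BwB$, and let $f_w: Y_w \to G$ be the first projection. By Lemma
\ref{formal} (iv), we have to show that $f_w$ is $G$-open. Suppose that $w \to w' = sws$ and $w' \neq w$.
There are two cases.

(a) $\ell(w') = \ell(w)$. Since $w' \neq w$, the exchange condition gives $\ell(sw) \neq \ell(ws)$. Up to
exchanging $w$ and $w'$, we can therefore write $w = su$ and $w' = us$ with $\ell(u) = \ell(w) - 1$.
For $(g, B') \in Y_w$, let $B_1$ be the unique Borel subgroup such that $(B', B_1)$ and
$(B_1, g \cdot B')$ are in relative positions $s$ and $u$. Then $(g, B_1) \in Y_{w'}$.
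Conversely, $g \cdot B'$ is recovered as the unique Borel subgroup $B_2$ such that $(B_1, B_2)$ and $(B_2, g \cdot B_1)$ are in
relative positions $u$ and $s$. So $Y_w \simeq Y_{w'}$ over $G$, and $f_w$ is $G$-open if and only if $f_{w'}$ is.

(b) $\ell(w') = \ell(w) - 2$. A point $(g, B') \in Y_w$ determines unique $B_1, B_2$ such that the
pairs
$$(B', B_1), \quad (B_1, B_2), \quad (B_2, g \cdot B')$$
are in relative positions $s$, $w'$ and $s$. The three points
$B_2$, $g \cdot B'$ and $g \cdot B_1$ lie on one fiber of $\B \to G/P_{\{s\}}$. Let $Y' \subset Y_w$
be the closed subset where $g \cdot B_1 = B_2$ and $Y''$ its complement.
The assignment $(g, B') \mapsto (g, B_1)$ defines morphisms
$$ Y' \to Y_{w'}, \qquad Y'' \to Y_{w's} $$
over $G$. In both cases $B_2$ is determined by $(g, B_1)$, and $B'$ is an arbitrary point, other than $B_1$ and $g^{-1} \cdot B_2$, of the fiber of
$\B \to G/P_{\{s\}}$ through $B_1$. So $Y'$ and $Y''$ are open subsets of
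$\pit^1$-bundles over $Y_{w'}$ and $Y_{w's}$, and the two morphisms are open. By Lemma \ref{formal} (ii) and (iii),
$f_w$ is $G$-open as soon as $f_{w'}$ and $f_{w's}$ are. Both $w'$ and $w's$ are shorter than $w$.

We now argue by induction on $\ell(w)$. Take a chain $w \to \cdots \to v$ as in Theorem \ref{GP}.
If the length is constant along the chain, then $f_w$ is $G$-open by (a) and Proposition \ref{minimal}.
This covers $w = 1$. Otherwise, we use (a) to reach the first step where the length drops, and we
conclude by (b) and the induction hypothesis.

Finally, by Lemma \ref{formal} (i), the set $A \cap BwB$ is dense in $\overline{A} \cap BwB$ for
each $w$. Taking the union over the cells of $X$ gives the last assertion.
\end{proof}

\begin{Cor} \label{classes}
Let $C' \neq C$ be conjugacy classes of $G$ such that $C' \subset \overline{C}$, and let $w \in W$.
Then every irreducible component of $C' \cap BwB$ lies in the closure of an irreducible
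component of $C \cap BwB$ of strictly larger dimension. In particular, if $C'$ meets $BwB$, then so does $C$, and
$$ \dim (C' \cap BwB) < \dim (C \cap BwB). $$
\end{Cor}
\begin{proof}
The set $C \cap BwB$ is open in $\overline{C} \cap BwB$, and it is dense by Theorem \ref{bruhat}.
An irreducible component of $C' \cap BwB$ is an irreducible subset of its complement. It therefore lies in the boundary of
an irreducible component of $C \cap BwB$.
\end{proof}

\begin{thebibliography}{NPV}

\bibitem[BR]{BR} P. Bardsley, R. W. Richardson, {\em \'Etale slices for algebraic transformation groups in
characteristic $p$}, Proc. London Math. Soc. 51 (1985), 295--317.

\bibitem[CLT]{CLT} K. Y. Chan, J.-H. Lu, S. K. M. To, {\em On intersections of conjugacy classes and Bruhat cells},
Transform. Groups 15 (2010), 243--260.

\bibitem[DL]{DL} P. Deligne, G. Lusztig, {\em Representations of reductive groups over finite fields},
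Ann. of Math. 103 (1976), 103--161.

\bibitem[DR]{DR} J. M. Douglass, G. R\"ohrle, {\em The Steinberg variety and representations of reductive groups},
J. Algebra 321 (2009), 3158--3196.

\bibitem[EG]{EG} E. W. Ellers, N. Gordeev, {\em Intersection of conjugacy classes with Bruhat cells in Chevalley groups},
Pacific J. Math. 214 (2004), 245--261.

\bibitem[GM]{GM} M. Geck, J. Michel, {\em ``Good'' elements of finite Coxeter groups and representations of
Iwahori-Hecke algebras}, Proc. London Math. Soc. 74 (1997), 275--305.

\bibitem[GP]{GP} M. Geck, G. Pfeiffer, {\em Characters of finite Coxeter groups and Iwahori-Hecke algebras},
Oxford University Press, 2000.

\bibitem[HN]{HN} X. He, S. Nie, {\em Minimal length elements of finite Coxeter groups},
Duke Math. J. 161 (2012), 2945--2967.

\bibitem[Jo]{Jo} A. Joseph, {\em On the variety of a highest weight module}, J. Algebra 88 (1984), 238--278.

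\bibitem[KW]{KW} M. Kamgarpour, B. Whitbread, {\em Counting points on braid varieties and the Deligne-Simpson problem},
arXiv:2603.20499.

\bibitem[Lu1]{Lu1} G. Lusztig, {\em On the finiteness of the number of unipotent classes},
Invent. Math. 34 (1976), 201--213.

\bibitem[Lu2]{Lu2} G. Lusztig, {\em From conjugacy classes in the Weyl group to unipotent classes},
Represent. Theory 15 (2011), 494--530.

\bibitem[Lu3]{Lu3} G. Lusztig, {\em On certain varieties attached to a Weyl group element}, arXiv:1012.2074.

\bibitem[Me1]{Me1} A. Melnikov, {\em On orbital variety closures in $\mathfrak{sl}_n$. I. Induced Duflo order},
J. Algebra 271 (2004), 179--233.

\bibitem[Me2]{Me2} A. Melnikov, {\em On orbital variety closures in $\mathfrak{sl}_n$. III. Geometric properties},
arXiv:math/0507504.

\bibitem[Me3]{Me3} A. Melnikov, {\em On varieties in an orbital variety closure in semisimple Lie algebras},
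J. Algebra 295 (2006), 44--50.

\bibitem[NPV]{NPV} D. K. Nakano, B. J. Parshall, D. C. Vella, {\em Support varieties for algebraic groups},
J. Reine Angew. Math. 547 (2002), 15--49.

\bibitem[Sp1]{Sp1} N. Spaltenstein, {\em On the fixed point set of a unipotent element on the variety of Borel subgroups},
Topology 16 (1977), 203--204.

\bibitem[Sp2]{Sp2} N. Spaltenstein, {\em Classes unipotentes et sous-groupes de Borel},
Lecture Notes in Math. 946, Springer, 1982.

\bibitem[St]{St} R. Steinberg, {\em On the desingularization of the unipotent variety},
Invent. Math. 36 (1976), 209--224.

\bibitem[SFB]{SFB} A. Suslin, E. M. Friedlander, C. P. Bendel, {\em Support varieties for infinitesimal group schemes},
J. Amer. Math. Soc. 10 (1997), 729--759.

\end{thebibliography}
\end{document}
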